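\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\emphi}[1]{\textbf{\emph{#1}}}

\title{Counting Differences without Unpacking:\\
Approximate Hamming Distance of Compressed Strings\\ in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two strings of length $N$ are given by grammars of total size $g$, where $N$ may be exponential in $g$. Testing whether they are equal is easy, but computing their Hamming distance is \#P-complete. The best previous algorithms we know of, exact or approximate, take about $\sqrt{N}$ time even when $g$ is polylogarithmic in $N$.

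We give a randomized $(1\pm\eps)$-approximation algorithm with running time $g\cdot 2^{O(\sqrt{\log N})}/\eps^2$. For constant $\eps$ this is optimal up to a factor of $N^{o(1)}$. The same bound holds for every fixed $L_p$ distance, for any metric on the alphabet, and for sampling a nearly uniform mismatch.

The algorithm resembles the coordinate probing that Har-Peled and Mahabadi \cite{hm17} use for robust nearest neighbor search. A sparse random sample tends to miss the few heavy parts of the input. Any part that can be bounded in terms of such a sample is therefore light, and can itself be sampled safely. We derive these bounds from the grammars alone, without comparing any symbols.
\end{abstract}

\section{Introduction}

A \emph{straight-line program} (SLP) is a context-free grammar that generates a single string. It is the standard model of dictionary compression, and Lempel--Ziv factorizations convert to it with logarithmic overhead \cite{ryt03}. An SLP with $g$ rules can generate a string of length $N=2^{\Theta(g)}$, so one wants algorithms whose cost is governed by $g$ rather than by $N$. See \cite{loh12} for a survey.

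The first question about two compressed strings is whether they are equal. Plandowski \cite{pla94} answered it in polynomial time, and random fingerprints answer it in $\tO(g)$ time, where $\tO$ hides factors polynomial in $\log N$. The next question is in how many positions they differ. Lifshits \cite{lif07} proved that this is \#P-complete. Abboud \emph{et~al.}~\cite{abbk17} gave the first running time that is polynomially sublinear in $N$, together with conditional lower bounds of the form $N^{\Omega(1)}$. Ganesh \emph{et~al.}~\cite{gkls22} improved the running time to $\tO(g\sqrt{N})$.

It is natural to settle for an approximation, but the standard tools stop at the same place. If the distance is $D$, then binary search with fingerprints lists all the mismatches in $\tO(g+D)$ time, and uniform sampling estimates $D$ in $\tO(g+N/(\eps^2D))$ time. Together they give $\tO(g+\sqrt{N}/\eps)$, and we know of no better bound. There is also reason for caution. It is NP-complete to decide whether two compressed binary strings have a $1$ in a common position \cite{loh06}, so their inner product is hard to approximate within any factor.

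This leaves the question of whether approximating the Hamming distance requires time polynomial in the uncompressed length. We show that it does not.

\subsection{Results}

All the algorithms below are randomized.

\begin{compactenum}[(A)]
\item \textsc{Hamming distance.} The Hamming distance of two strings of length $N$, given by SLPs of total size $g$, can be approximated within a factor of $1\pm\eps$ in time
\[
g\cdot 2^{O(\sqrt{\log N})}/\eps^2 .
\]
See Theorem~\ref{thm:main}. Since $\Omega(g)$ time is necessary, the complexity for constant $\eps$ is determined up to a factor of $N^{o(1)}$.

\smallskip
\item \textsc{Other distances.} The same holds for $\sum_j\rho(x_j,y_j)^p$, for every metric $\rho$ on the alphabet and every fixed $p\ge1$. This covers the $L_p$ distances between compressed vectors, and the total variation and Hellinger distances between compressed distributions.

\smallskip
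\item \textsc{Sampling, and several strings.} Within the same time one can sample a mismatch from a distribution that is $\eps$-close to uniform. With an extra factor of $k^{O(1)}$, one can approximate the cost of the best consensus string for $k$ compressed strings. See Section~\ref{sec:apps}.

\smallskip
\item \textsc{Small probes.} The algorithm works by choosing a weighted set of coordinates and comparing the strings only there. If more time is allowed for the choice, then $\tO(g/\eps^2)$ coordinates suffice. See Section~\ref{sec:small}.
\end{compactenum}

\smallskip
In terms of $g$ alone, the running time in (A) is at most $2^{O(\sqrt g)}/\eps^2$. We do not obtain time polynomial in $g$ for all $N$, and that problem remains open.

\subsection{Related Work}

The closest algorithm in outline is the equality test of Plandowski \cite{pla94}. It maintains a set of claims that two pieces of the strings agree, splits the claims into smaller ones, and discards redundant claims using the periodicity lemma. That pruning preserves whether there is a mismatch, but not how many there are. We replace it by unbiased sampling.

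Approximate Hamming distances of uncompressed strings have been studied extensively, both offline \cite{cgkkp20,fkn26} and in streams \cite{cgkkp20,uzn26}. Those algorithms address all the alignments of a pattern with a text, and their running time is polynomial in the uncompressed length.

\paragraph{Sparsification.}
Our sampling step has several ancestors. Koutis \cite{kou14} sparsifies a graph by sampling the edges that have short detours in a bundle of spanners, and Chu \emph{et~al.}~\cite{chu18} use decompositions into short cycles. Using a uniform sample to find the important elements goes back to Clarkson and Shor \cite{cs89}, and was applied to matrices by Cohen \emph{et~al.}~\cite{coh15}. The fact that a few shifts can represent many is the subject of Cayley graph sparsification \cite{kps24,bklm25,bkmt26}. We do not use those theorems, since we need an algorithm that takes far less time than the number of possible shifts.

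\paragraph{Borrowed tools.}
We use the ball growing of Awerbuch \cite{awe85}, and the digit-by-digit cancellation of Blum \emph{et~al.}~\cite{bkw03} and Wagner \cite{wag02}. We also use the standard fact that every substring has an occurrence crossing the middle of a grammar rule (see, e.g., \cite{kp18}). These are all proved below in the form we need. The only external result that the algorithm relies on is the balancing theorem of Ganardi \emph{et~al.}~\cite{gjl21}.

\subsection{Techniques}

Har-Peled and Mahabadi \cite{hm17} search for nearest neighbors when $k$ coordinates may be corrupted. Their data-structure rests on two facts. First, a sample of the coordinates taken at a rate of about $1/k$ has a good chance of missing the $k$ worst ones. Second, if no coordinate carries more than about a $1/k$ share of the distance, then a rescaled sample has small variance. In our algorithm, an analogue of the first fact certifies the hypothesis of the second.

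\paragraph{A sketch of the technique.}
We maintain a weighted set of intervals of positions, starting with the whole range. We repeatedly cut every interval in half. When there are too many intervals, we discard some of them at random and double the weights of others. In the end the intervals are single coordinates, and we read them.

The danger is that one interval may contain most of the mismatches. We cannot test for this directly, as that is the problem we are trying to solve.

\paragraph{The light, the heavy, and the explained.}
At any one scale, the substrings of the input are shifted pieces of $O(g+\log N)$ fixed strings. An interval compares one such piece with another. We view it as an edge of a graph, labeled by the relative shift of the two pieces. Suppose that a short walk along other edges has the same endpoints and the same total shift. We then call the interval \emph{explained}. By the triangle inequality, each of its mismatches forces a mismatch in or next to an interval of the walk.

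This alone does not make the interval light, since the walk may use heavy intervals. So we split the intervals at random into $J$ groups, and allow only walks within a group. From the viewpoint of one interval, the rest of its group is a sample at rate $1/J$, which usually avoids the heavy intervals. Whatever it explains is then light.

\paragraph{Finding the walks.}
A graph with many more edges than vertices has many short cycles, but we need walks whose shifts agree exactly, and there are up to $N$ possible shifts. We cancel the shifts $\sqrt{\log N}$ bits at a time, doubling the length of the walks at each stage. This is the source of the factor $2^{O(\sqrt{\log N})}$.

\section{Preliminaries}

\subsection{The problem}

\begin{defn}
An \emphi{SLP} over an alphabet $\Sigma$ is an acyclic grammar with a start symbol, in which each nonterminal $A$ has one rule. The rule is either $A\to BC$, with $B,C$ nonterminals, or $A\to a$, with $a\in\Sigma$. The \emph{expansion} of $A$ is the string derived from it. The \emph{size} of the SLP is its number of rules, and its \emph{height} is the height of its parse tree.
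\end{defn}

The input consists of SLPs of total size $g$ for strings $x=x_0\cdots x_{N-1}$ and $y=y_0\cdots y_{N-1}$, where $N\ge2$. Fix a metric $\rho$ on $\Sigma$ and a constant $p\ge1$, and let
\[
\psi_j=\rho(x_j,y_j)^p,\qquad D=\sum_j\psi_j .
\]
The Hamming distance $\Ham(x,y)$ is the case where $\rho(a,a')=1$ for all $a\ne a'$.

We use a RAM with words of $\Theta(\log N)$ bits. A symbol fits in a word, and evaluating $\rho^p$ or doing arithmetic on its values takes constant time. We assume $1/N\le\eps\le1$, since for smaller $\eps$ there is time to decompress the input. Intervals are sets of integers.

\begin{defn}\label{def:probe}
An \emphi{$\eps$-probe} is a random vector $w=(w_0,\dots,w_{N-1})$ of nonnegative weights with the following properties.
\begin{compactenum}[\quad(i)]
\item $\Ex[w_j]=1$ for every $j$.
\item For every fixed vector $f$ with $0\le f_j\le\psi_j$ for all $j$,
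\[
\Ex\Bigl|\sum\nolimits_j w_jf_j-\sum\nolimits_j f_j\Bigr|\le\eps D .
\]
\end{compactenum}
Its \emph{size} is the maximum possible number of nonzero weights.
\end{defn}

In the language of \cite{hm17}, a probe is a random weighted projection onto a subset of the coordinates.

\subsection{Padding, balancing, and parameters}

\begin{theorem}[\cite{gjl21}]\label{thm:balance}
An SLP of size $g$ for a string of length $N$ can be converted, in $O(g)$ time, into an SLP for the same string of size $O(g)$ and height $O(\log N)$.
\end{theorem}

Let $n=\lceil\log_2N\rceil$. Fix a filler symbol in $\Sigma$, and let both $x_j$ and $y_j$ be this symbol for $j\notin[0,N)$, so that $\psi_j=0$ there. Let $S$ be the concatenation of $x$ and $y$, each taken over the positions $[-2^n,2^{n+1})$. A run of fillers needs $O(n)$ rules. By Theorem~\ref{thm:balance}, we may thus assume that we have an SLP for $S$ with $g'=O(g+n)$ rules and height $O(n)$. We store the length of every expansion, so any symbol of $S$ can be read in $O(n)$ time.

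Throughout, we set
\[
K=2^{\lceil\sqrt n\,\rceil},\qquad
h=\min\bigl\{i : K^i\ge(2n+3)2^n\bigr\},\qquad
\sigma=(2n+3)2^h .
\]
Then $h\le\sqrt n+O(1)$, and both $K$ and $\sigma$ are $2^{O(\sqrt n)}$.

\section{Short walks with a prescribed shift}\label{sec:walks}

\subsection{Definition of the problem}

\begin{defn}
A \emphi{shift graph} is a directed multigraph without loops, in which every edge $e$ has an integer \emph{shift} $\tau_e$ with $|\tau_e|<2^n$. A walk may repeat edges and may traverse them in either direction. Its shift is the sum of $\tau_e$ over its forward steps, minus the sum of $\tau_e$ over its backward steps.

An edge $e$ from $u$ to $v$ is \emphi{explained} if there is a walk from $u$ to $v$ that avoids $e$, has at most $\sigma$ steps, and has shift $\tau_e$.
\end{defn}

We are given a shift graph with at most $V$ vertices and $m\le2^n$ edges. The task is to find many explained edges.

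\subsection{Algorithm}

\paragraph{Growing balls.}
Ignore the directions of the edges. While an edge remains, pick a root that has an incident edge. Let $B_i$ be the ball of radius $i$ around the root in the remaining graph, and let $t_i$ be the number of remaining edges with an endpoint in $B_i$. Take the least $i\ge1$ with $t_i\le2t_{i-1}$. Record $B_i$ and a breadth-first tree for it. Then delete $B_i$ and all its incident edges.

\paragraph{Canceling digits.}
Each recorded ball is handled separately. Let $\varphi(v)$ be the shift of the tree path from the root to $v$. For each non-tree edge $e$ from $u$ to $v$ inside the ball, let
\[
\theta_e=\varphi(u)+\tau_e-\varphi(v).
\]
Start with an empty table whose slots are the pairs $(i,d)$ with $1\le i\le h$ and $1\le d<K$. Process these edges one at a time. For an edge $e$, set $z=\theta_e$, and do the following for $i=1,\dots,h$.
\begin{compactenum}[\quad1.]
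\item Replace $z$ by $|z|$, and let $d=\lfloor z/K^{h-i}\rfloor$. If $d=0$, go to the next $i$.
\item If slot $(i,d)$ is empty, store $z$ in it, \emph{mark} $e$, and stop processing $e$.
\item Otherwise, subtract the content of slot $(i,d)$ from $z$.
\end{compactenum}
If $e$ passes through all $h$ stages without being marked, \emph{report} it.

\subsection{Analysis}

\begin{lemma}\label{lem:balls}
Every recorded ball has radius at most $n+1$, and at least $m/2$ edges lie inside recorded balls.
\end{lemma}

\begin{proof}
Let $i$ be the radius chosen for a ball. By minimality, $t_{i-1}\ge2^{i-1}t_0\ge2^{i-1}$. As $t_{i-1}\le m\le2^n$, we have $i\le n+1$. Every edge counted by $t_{i-1}$ has both endpoints in $B_i$, and $t_{i-1}\ge t_i/2$. So at least half of the edges deleted with each ball lie inside it.
\end{proof}

\begin{lemma}\label{lem:digits}
Every reported edge is explained.
\end{lemma}

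\begin{proof}
For a non-tree edge $e$ from $u$ to $v$ in a ball, let $C_e$ be the closed walk that goes from the root to $u$ in the tree, crosses $e$, and returns in the tree. It has at most $2n+3$ steps and shift $\theta_e$. In particular, $|\theta_e|<(2n+3)2^n\le K^h$.

By induction, $|z|<K^{h-i+1}$ at the start of stage $i$. Indeed, this bound gives $d<K$. If $d=0$, then already $|z|<K^{h-i}$. If a subtraction takes place, then both numbers lie in $[dK^{h-i},(d+1)K^{h-i})$, so their difference is smaller than $K^{h-i}$ in absolute value. Hence $z=0$ after stage $h$.

Next, the content of a slot $(i,d)$ is a sum of at most $2^{i-1}$ terms $\pm\theta_{e'}$, with repetitions allowed, where the edges $e'$ are marked. To see this, note that the stored value is $\pm\theta_{e'}$ for the edge $e'$ marked at that moment, plus at most one signed table entry from each earlier stage. By induction on $i$, the number of terms is at most $1+\sum_{j<i}2^{j-1}=2^{i-1}$.

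Now let $e$ be a reported edge from $u$ to $v$. Since its final value is $0$, the number $\theta_e$ is a signed sum of at most one entry from each stage. It is thus a sum of at most $2^h-1$ terms $\pm\theta_{e'}$ with $e'$ marked. Walk from $u$ to the root in the tree. For each term, traverse $C_{e'}$ forward or backward according to its sign. Then walk to $v$ in the tree. This walk has shift $-\varphi(u)+\theta_e+\varphi(v)=\tau_e$, and its length is at most
\[
2(n+1)+(2^h-1)(2n+3)\le\sigma .
\]
It uses only tree edges and marked edges, so it avoids $e$.
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:walks}
Given a shift graph with at most $V$ vertices and $m\le2^n$ edges, one can find at least $m/2-VhK$ explained edges, deterministically, in $O(V+hK+mh)$ time.
\end{theorem}

\begin{proof}
A ball with $s$ vertices has $s-1$ tree edges. It has at most $h(K-1)$ marked edges, since each one fills a slot. These are together at most $shK$ edges, and all its other inner edges are reported. The balls are disjoint, so the count follows from Lemmas~\ref{lem:balls} and~\ref{lem:digits}.

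Growing a ball takes time proportional to the number of edges deleted with it. Each edge then spends $O(h)$ time in the table. One table serves all the balls, if we clear the filled slots after each ball.
\end{proof}

\section{Probing compressed strings}\label{sec:probe}

\subsection{Intervals as edges}

For a rule $A\to BC$ of the SLP for $S$, let $E_A:\mathbb{Z}\to\Sigma$ be the expansion of $A$, placed so that the expansion of $C$ starts at index $0$, and extended by fillers on both sides.

Fix a power of two $L\le2^n$, and let
\[
b=\lceil L/(\sigma+1)\rceil .
\]
A \emph{dyadic interval} of length $L$ is an interval $I=[a,a+L)\subseteq[0,2^n)$ with $a$ divisible by $L$. We associate an edge with each such interval.

Consider the part of $S$ that holds $x_{a-L}\cdots x_{a+2L-1}$, and descend the parse tree to the lowest node that contains it. As this part has length at least $3$, the node has a rule $A\to BC$, and the part meets both children. Hence there is an integer $o$, with $-2L<o<L$, such that $x_{a+j}=E_A(o+j)$ for all $-L\le j<2L$. Write $o=bq+r$ with $0\le r<b$. We take the triple $u=(\mathsf{left},A,q)$ as a vertex, and give it the string
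\[
Z_u(i)=E_A(bq+i),\qquad i\in\mathbb{Z}.
\]
This string depends only on $u$ and $L$, and not on $I$. It is used only in the analysis.

Doing the same for $y$, with the tag $\mathsf{right}$, gives a vertex $v$ and a remainder $r'$. Thus
\[
x_{a+j}=Z_u(r+j)\quad\text{and}\quad y_{a+j}=Z_v(r'+j),\qquad\text{for }-L\le j<2L .
\]

\begin{defn}
The \emphi{edge of $I$} goes from $u$ to $v$ and has shift $\tau=r'-r$. We call $r$ the \emph{remainder} of $I$. The \emphi{graph} of a set of dyadic intervals of length $L$ is the shift graph formed by their edges.
\end{defn}

The edge of an interval is computed in $O(n)$ time. It satisfies $|\tau|\le b-1<2^n$, and
\begin{equation}\label{eq:edge}
\psi_{a+i-r}=\rho\bigl(Z_u(i),Z_v(i+\tau)\bigr)^p
\qquad\text{whenever }-L\le i-r<2L .
\end{equation}
The integer $q$ takes at most $3L/b+2\le3\sigma+5$ values. So, for each $L$, the number of possible vertices is at most
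\[
V=2g'(3\sigma+5).
\]

\subsection{The algorithm}

\paragraph{Parameters.}
Let $R=16n(n+1)$. Let $J$ be the least power of two with $J\ge9R^2\sigma^p/\eps^2$, and let $Q=8JVhK$.

\paragraph{Levels.}
The algorithm maintains a set of \emph{live} dyadic intervals of equal length, each with a weight. Initially the only one is $[0,2^n)$, with weight $1$. For $L=2^{n-1},2^{n-2},\dots,1$, it does the following.
\begin{compactenum}[\quad1.]
\item Replace each live interval by its two halves, which inherit its weight.
\item While there are $Q$ live intervals of the same weight, pick $Q$ such intervals and apply a thinning round to them.
\end{compactenum}

\paragraph{A thinning round.}
Assign each of the $Q$ intervals, independently and uniformly, to one of $J$ groups. Apply Theorem~\ref{thm:walks} to the graph of each group. This is allowed, since there are at most $2^n$ intervals. The total number of reported edges is at least
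\[
Q/2-JVhK=3Q/8 .
\]
Take $Q/4$ of the corresponding intervals and arrange them in $Q/8$ pairs. For each pair, toss a fresh fair coin to choose one of its two intervals. Double the weight of the chosen interval, and delete the other.

\paragraph{Output.}
At any moment, let $w_j$ be the weight of the live interval that contains $j$, or $0$ if there is none. At the end the live intervals are single coordinates, and the algorithm outputs the nonzero weights $w_j$ with $j<N$.

\subsection{Analysis}

\subsubsection{Size and running time}

\begin{lemma}\label{lem:size}
There are always fewer than $2(n+1)Q$ live intervals. Each level has at most $16(n+1)$ thinning rounds. The running time is $O(g+nRQ)$.
\end{lemma}

\begin{proof}
Both splitting and thinning preserve $\sum_{j\in[0,2^n)}w_j=2^n$. All weights are powers of two, so they take at most $n+1$ values. At the end of a level there are thus fewer than $(n+1)Q$ live intervals, and splitting doubles this number. A round deletes $Q/8$ intervals, which gives the bound on the number of rounds.

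A round spends $O(nQ)$ time computing edges, and $O(J(V+hK)+Qh)=O(nQ)$ time in Theorem~\ref{thm:walks}. There are at most $R$ rounds in total. Splitting takes $O(nQ)$ time per level.
\end{proof}

\subsubsection{Explained intervals are no heavier than their group}

\begin{defn}
The \emphi{mass} and the \emphi{extended mass} of an interval $I=[a,a+L)$ are
\[
c(I)=\sum_{a\le j<a+L}\psi_j
\qquad\text{and}\qquad
c^+(I)=\sum_{a-L\le j<a+2L}\psi_j .
\]
\end{defn}

The extended masses of all the dyadic intervals of one length sum to at most $3D$.

\begin{lemma}\label{lem:light}
Let $\mathcal{G}$ be a set of dyadic intervals of length $L$. If the edge of $I\in\mathcal{G}$ is explained in the graph of $\mathcal{G}$, then
\[
c(I)\le\sigma^p\sum_{I'\in\mathcal{G}\setminus\{I\}}c^+(I').
\]
\end{lemma}

\begin{proof}
Let the edge of $I$ go from $u$ to $v$ with shift $\tau$, and let $r$ be the remainder of $I$. Let $u=u_0,u_1,\dots,u_s=v$ be the vertices of an explaining walk, where $s\le\sigma$. Let $\pi_t$ be the shift of its first $t$ steps. Then $\pi_0=0$, $\pi_s=\tau$, and $|\pi_t|\le\sigma(b-1)$ for all $t$. Put
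\[
d_t(i)=\rho\bigl(Z_{u_{t-1}}(i+\pi_{t-1}),\,Z_{u_t}(i+\pi_t)\bigr).
\]
By Eq.~\eqref{eq:edge}, the triangle inequality, and the convexity of the $p$th power,
\[
c(I)=\sum_{r\le i<r+L}\rho\bigl(Z_u(i),Z_v(i+\tau)\bigr)^p
\le\sigma^{p-1}\sum_{t=1}^{s}\ \sum_{r\le i<r+L}d_t(i)^p .
\]

Fix $t$. Let step $t$ use the edge of $I_t\in\mathcal{G}\setminus\{I\}$. Say this edge goes from $u'$ to $v'$ with shift $\tau'$, and let $r_t$ be the remainder of $I_t$. Set $\pi=\pi_{t-1}$ if the step is forward, and $\pi=\pi_t$ if it is backward. In both cases
\[
d_t(i)=\rho\bigl(Z_{u'}(i+\pi),\,Z_{v'}(i+\pi+\tau')\bigr).
\]
As $i$ ranges over $[r,r+L)$, the number $i+\pi-r_t$ ranges over $L$ consecutive integers, starting at $r-r_t+\pi$. We have
\[
|r-r_t+\pi|\le(\sigma+1)(b-1)<L,
\]
so all these integers lie in $[-L,2L)$. By Eq.~\eqref{eq:edge} for $I_t$, the values $d_t(i)^p$ are therefore distinct terms of the sum $c^+(I_t)$. Hence
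\[
c(I)\le\sigma^{p-1}\sum_{t=1}^s c^+(I_t)\le\sigma^p\max_t c^+(I_t),
\]
which implies the claim.
\end{proof}

\subsubsection{On the error of a single round}

Fix a vector $f$ with $0\le f_j\le\psi_j$, and let $f(I)=\sum_{j\in I}f_j$. We track the estimate $X=\sum_jw_jf_j$. Splitting does not change any $w_j$.

\begin{lemma}\label{lem:round}
Condition on the execution up to the start of a thinning round. Let $M=\sum_I\omega_I\,c^+(I)$, where the sum is over the live intervals and $\omega_I$ is the weight of $I$. Then the round preserves the expectation of every $w_j$, and the change $\Delta$ in $X$ satisfies
\[
\Ex|\Delta|\le\sqrt{\sigma^p/J}\cdot M .
\]
\end{lemma}

\begin{proof}
Let $\mathcal{I}$ be the set of $Q$ intervals in the round, and let $\omega$ be their common weight. First fix the groups, and with them the pairs. Each paired interval gets weight $0$ or $2\omega$ with equal probability, which proves the first claim.

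A pair $\{I,I'\}$ adds $\pm\omega\,(f(I)-f(I'))$ to $X$, and the signs for different pairs are independent and uniform. Since $0\le f(I)\le c(I)$, and likewise for $I'$, we have $(f(I)-f(I'))^2\le c(I)^2+c(I')^2$. Let $\mathcal{G}(I)$ be the group of $I$. Every paired interval is explained in its group, so Lemma~\ref{lem:light} gives
\[
\Ex\bigl[\Delta^2\bigm|\text{groups}\bigr]
\le\omega^2\sum_{I\text{ paired}}c(I)^2
\le\omega^2\sigma^p\sum_{I\in\mathcal{I}}c(I)\sum_{I'\in\mathcal{G}(I)\setminus\{I\}}c^+(I').
\]
The last expression does not depend on which intervals were paired. Two distinct intervals share a group with probability $1/J$. Averaging over the groups, and using $c\le c^+$,
\[
\Ex[\Delta^2]\le\frac{\sigma^p}{J}
\Bigl(\omega\sum_{I\in\mathcal{I}}c(I)\Bigr)
\Bigl(\omega\sum_{I'\in\mathcal{I}}c^+(I')\Bigr)
\le\frac{\sigma^p}{J}M^2 .
\]
Finally, $\Ex|\Delta|\le\sqrt{\Ex[\Delta^2]}$.
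\end{proof}

\subsubsection{Adding up the rounds}

\begin{lemma}\label{lem:probe}
The output of the algorithm is an $\eps$-probe.
\end{lemma}

\begin{proof}
Add idle rounds so that every level has exactly $16(n+1)$ rounds, which is possible by Lemma~\ref{lem:size}. There are now exactly $R$ rounds, and the level of the $t$th round is not random. Initially $w_j=1$ for all $j\in[0,2^n)$. By Lemma~\ref{lem:round}, $\Ex[w_j]=1$ before and after every round. This gives Definition~\ref{def:probe}\,(i).

Let $M_t$ and $\Delta_t$ be the quantities of Lemma~\ref{lem:round} for round $t$. At the start of this round, every dyadic interval of the current length has expected weight $1$, where an interval that is not live has weight $0$. Therefore
\[
\Ex[M_t]=\sum_Ic^+(I)\le3D .
\]
Initially $X=\sum_jf_j$. So the final value of $X$ satisfies
\[
\Ex\Bigl|X-\sum\nolimits_jf_j\Bigr|
\le\sum_{t=1}^R\Ex|\Delta_t|
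\le3RD\sqrt{\sigma^p/J}
\le\eps D,
\]
by the choice of $J$.
\end{proof}

\subsection{The result}

\begin{theorem}\label{thm:main}
Let $p\ge1$ be a constant, and let $x,y\in\Sigma^N$ be given by SLPs of total size $g$. For $\eps\in(0,1]$, let
\[
T=g\cdot2^{O(\sqrt{\log N})}/\eps^2 .
\]
\begin{compactenum}[\quad(A)]
\item In time $T$ one can sample a weight vector with at most $T$ nonzero entries. Its distribution is an $\eps$-probe for every metric $\rho$ on $\Sigma$.
\item For any metric $\rho$ on $\Sigma$ and any $\delta\in(0,1/2)$, one can compute in $O(T\log(1/\delta))$ time a number that, with probability at least $1-\delta$, is within a factor of $1\pm\eps$ of $\sum_j\rho(x_j,y_j)^p$. In particular, this holds for $\Ham(x,y)$.
\end{compactenum}
\end{theorem}

\begin{proof}
We have $R=O(n^2)$, $J=2^{O(\sqrt n)}/\eps^2$, and $V=g\cdot2^{O(\sqrt n)}$. Thus $Q=g\cdot2^{O(\sqrt n)}/\eps^2$. The algorithm never evaluates $\rho$, so (A) follows from Lemmas~\ref{lem:size} and~\ref{lem:probe}.

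For (B), sample an $(\eps/4)$-probe and compute $X=\sum_jw_j\psi_j$, spending $O(n)$ time on each nonzero weight. If $D=0$ then $X=0$. Otherwise, Markov's inequality shows that $|X-D|\le\eps D$ with probability at least $3/4$. Return the median of $O(\log(1/\delta))$ independent runs.
\end{proof}

\begin{remark}
Time $\Omega(g)$ is necessary whenever $C\log N\le g\le N$, for a large enough constant $C$. Take two strings of length $\Theta(g)$, give each symbol its own rule, and pad both strings to length $N$ with the same run. Any multiplicative approximation must distinguish distance $0$ from distance $1$. This requires reading a constant fraction of the rules.
\end{remark}

\begin{remark}
A (non-overlapping) LZ77 factorization with $z$ phrases can be converted to an SLP of size $O(z\log N)$ in $O(z\log N)$ time \cite{ryt03}. So Theorem~\ref{thm:main} also holds for such inputs, with $z$ in place of $g$.
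\end{remark}

\section{Applications and a refinement}\label{sec:apps}

\subsection{Sampling a mismatch}

\begin{corollary}
Suppose that $x\ne y$. In time $g\cdot2^{O(\sqrt{\log N})}/\eps^2$ one can either fail or output a position, so that the probability $P_j$ of outputting $j$ satisfies $\sum_j|P_j-\psi_j/D|\le\eps$.
\end{corollary}

\begin{proof}
Sample an $\eps$-probe and let $X=\sum_jw_j\psi_j$. If $X=0$, fail. Otherwise, output $j$ with probability $w_j\psi_j/X$. Read $1/X$ as $0$ when $X=0$. Since $\Ex[w_j]=1$, we have
\[
P_j-\psi_j/D=\Ex\bigl[w_j\psi_j(1/X-1/D)\bigr].
\]
Summing absolute values over $j$ gives at most $\Ex\bigl[X\,|1/X-1/D|\bigr]\le\Ex|1-X/D|\le\eps$.
\end{proof}

In particular, the probability of failure is at most $\eps$.

\subsection{The consensus of several strings}

\begin{corollary}
Let $x^1,\dots,x^k\in\Sigma^N$ be given by SLPs of total size $g$, and let
\[
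F=\min_{z\in\Sigma^N}\sum_{i=1}^k\Ham(x^i,z).
\]
One can approximate $F$ within a factor of $1\pm\eps$, with probability at least $3/4$, in time $k^{O(1)}g\cdot2^{O(\sqrt{\log N})}/\eps^2$.
\end{corollary}

\begin{proof}
Let $F_j$ be $k$ minus the largest multiplicity among the symbols $x^1_j,\dots,x^k_j$. Then $F=\sum_jF_j$. We have $1\le F_j\le k$ if these symbols are not all equal, and $F_j=0$ otherwise. In particular, $\Ham(x^1,x^i)\le F$ for all $i$.

For $i\ge2$, let $f^i_j=F_j/k$ if $i$ is the least index with $x^i_j\ne x^1_j$, and let $f^i_j=0$ otherwise. Then $F=k\sum_{i\ge2}\sum_jf^i_j$. Also, $f^i$ is bounded by the indicator vector of the mismatches between $x^1$ and $x^i$.

Estimate $\sum_jf^i_j$ using an $\eps/(4k^2)$-probe for the Hamming distance of this pair. Each value $f^i_j$ that is needed can be computed in $k^{O(1)}n$ time. The expected error in the resulting estimate of $F$ is at most $k\cdot k\cdot\eps F/(4k^2)=\eps F/4$. The claim follows from Markov's inequality.
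\end{proof}

\subsection{Trading time for size}\label{sec:small}

The factor $2^{O(\sqrt{\log N})}$ is the price of finding the walks quickly. It is not inherent in the size of a probe.

\begin{theorem}
Under the assumptions of Theorem~\ref{thm:main}, there is an $\eps$-probe of size $g\,(\log N)^{O(1)}/\eps^2$. It can be sampled in $gN^{O(1)}/\eps^2$ time.
\end{theorem}

\begin{proof}
Replace the table of Section~\ref{sec:walks} by the following rule. Report $e$ if $\theta_e$ is a combination, with coefficients in $\{-1,0,1\}$, of the values $\theta_{e'}$ of the edges already marked in its ball. Otherwise, mark $e$.

The marked values in a ball have distinct subset sums. Indeed, if two different subsets had the same sum, then the last marked edge in their symmetric difference would have been reported. So if $t\ge1$ edges are marked, then $2^t\le2t(2n+3)2^n$. This implies $t\le t^*$ for some $t^*=O(n)$. The rule can be checked by exhaustive search in $3^{t^*}\cdot O(n)=N^{O(1)}$ time.

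The walk built in Lemma~\ref{lem:digits} now has at most $(2n+3)(t^*+1)=O(n^2)$ steps. Use this number as $\sigma$. The count in Theorem~\ref{thm:walks} then holds with $t^*+1$ in place of $hK$. The size and error bounds of Section~\ref{sec:probe} use only these two facts, and they now give $Q=g\,n^{O(1)}/\eps^2$.
\end{proof}

\section{Conclusions}

The Hamming distance of compressed strings is \#P-complete to compute, yet it can be approximated in time linear in the compressed size, up to a factor of $N^{o(1)}$. The main remaining question is whether time polynomial in $g$ and $1/\eps$ is possible. Section~\ref{sec:small} shows that probes of the right size exist. Finding them by our method requires short integer relations among numbers of $O(\log N)$ bits, and we do not know how to find these in time polynomial in $\log N$. We treat the shifts as arbitrary integers, although they come from a grammar, and a faster algorithm might exploit this. It would also be interesting to know what approximation is achievable for the edit distance of compressed strings in time $g^{O(1)}N^{o(1)}$.

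\end{document}
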